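\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Bernstein's theorem with bounded flux and periodic data]{Bernstein's theorem for planar elliptic equations with bounded flux and periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire solutions of $\dv a(x,Du)=0$ in $\R^2$, where $a$ is bounded and periodic in $x$, with no growth condition on $u$. If the cell problem is solvable, every solution is an affine function plus a periodic function, unless the closed convex hull of the range of the homogenization operator is a triangle or a quadrilateral. For variational integrals of linear growth, this determines exactly which Wulff shapes force Bernstein's theorem, and it settles the rotationally symmetric case. As applications, we classify the entire minimal graphs over the universal cover of any Riemannian two-torus and treat graphs of periodic mean curvature.
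\end{abstract}

\maketitle

\section{Introduction}

This paper deals with entire solutions $u\in C^2(\R^2)$ of
\begin{equation}\label{main}
\dv a(x,Du(x))=0,\qquad x\in\R^2 .
\end{equation}
Throughout, the field $a\in C^1(\R^2\times\R^2;\R^2)$ is bounded. It is periodic, i.e.,
$$a(x+k,\xi)=a(x,\xi)\quad\mbox{for all }k\in\Z^2,$$
and strictly monotone, i.e.,
$$\cE(x,\xi,\eta):=(a(x,\xi)-a(x,\eta))\cdot(\xi-\eta)>0\quad\mbox{for }\xi\neq\eta .$$
The model is the minimal surface equation, where $a=\xi/\sqrt{1+|\xi|^2}$. An equation with bounded flux is never uniformly elliptic. We assume nothing about the rate at which it degenerates, and nothing about the growth of $u$.

Two lines of work lead to our problem. The first begins with Bernstein's theorem \cite{Be} that entire minimal graphs over $\R^2$ are planes. Bers \cite{Bers}, Finn \cite{Fi}, Jenkins \cite{Je} and Simon \cite{Si} extended it to equations whose degeneracy is modelled on that of the minimal surface equation; see also \cite{Mi,FSV}. It has remained open to what extent the theorem holds for general strictly convex integrands of \emph{linear growth}, even for those of the form $g(|Du|)$. Bildhauer and Fuchs \cite{BF} obtained Bernstein type results under additional conditions on the solution. In August 2026 they proved the theorem for $g(|Du|)$ under an additional condition on $g$, and guessed that it breaks down without that condition \cite{FB}. Very recently, Fuchs \cite{Fu} showed that a solution whose gradient does not grow too fast is either affine or has a gradient omitting at most one value. He left open whether the second case occurs.

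The second line concerns periodic data. Avellaneda and Lin \cite{AL} described the solutions of polynomial growth of linear equations, and Moser and Struwe \cite{MS} the solutions of linear growth of uniformly elliptic quasilinear equations. Caffarelli and Li \cite{CL} proved the periodic version of the J\"orgens--Calabi--Pogorelov theorem; see \cite{JLTT,HT} for recent extensions. Li and Liang \cite{LL} gave a general scheme for fully nonlinear equations. They solve a cell problem to define a homogenization operator, blow the solution down, and use its differences along the lattice to pass from the blow-down back to the solution. To our knowledge, no periodic version of Bernstein's theorem has been available, even for minimal graphs.

We adapt the scheme of \cite{LL} to solve both problems. Since $u$ obeys no growth bound, we blow down its conjugate function, which is Lipschitz continuous because $a$ is bounded. In the statements, $\cP$ denotes the space of $\Z^2$-periodic functions in $C^2(\R^2)$ with mean zero on $Q=[0,1]^2$.
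\bigskip

\noindent
\textbf{1.1. Equations with periodic coefficients.} We suppose that one of the following two hypotheses holds.

\textbf{(H1):} $a\in C^\infty$, $D_\xi a(x,\xi)\eta\cdot\eta>0$ whenever $\eta\ne0$, and for every $p\in\R^2$ the cell problem
\begin{equation}\label{cell}
\dv a(x,p+Dv_p)=0
\end{equation}
has a solution $v_p\in\cP$.

\textbf{(H2):} $a(x,\xi)=DF(\xi)$, where $F\in C^2(\R^2)$ and $D^2F>0$ outside a bounded set.

Under (H2), the cell problem is solved by $v_p=0$. In both cases $v_p$ is unique, and we define the homogenization operator $\bar a$ and the compact convex set $\cW$ by
$$\bar a(p)=\int_Q a(x,p+Dv_p)\,dx,\qquad \cW=\overline{\operatorname{conv}}\ \bar a(\R^2).$$
The set $\cW$ always has nonempty interior.

\begin{thm}\label{thA}
Let $a$ satisfy (H1) or (H2), and assume that $\cW$ is neither a triangle nor a quadrilateral. Then for every solution $u\in C^2(\R^2)$ of \eqref{main} there are $p\in\R^2$ and $c\in\R$ such that
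$$u(x)=p\cdot x+c+v_p(x).$$
\end{thm}

\begin{rmk}
For degenerate equations, \cite{LL} assumes that the solution has bounded Hessian and that the homogenization operator has a Liouville property. Theorem \ref{thA} needs no bound on the solution, and it uses $\bar a$ only through the shape of its range.
\end{rmk}
\bigskip

\noindent
\textbf{1.2. Variational integrals of linear growth.} Call $F\in C^2(\R^2)$ \emph{admissible} if it is strictly convex, $|F(\xi)|\le C(1+|\xi|)$, and $D^2F>0$ outside a bounded set. Then $DF$ is bounded. The closed convex hull $\cW_F$ of $DF(\R^2)$ is the Wulff shape of $F$; its support function is $\lim_{t\to\infty}F(t\xi)/t$.

\begin{thm}\label{thB}
Let $\cW\subset\R^2$ be a compact convex set with nonempty interior. The following are equivalent.

(i) For every admissible $F$ with $\cW_F=\cW$, all solutions $u\in C^2(\R^2)$ of $\dv DF(Du)=0$ are affine.

(ii) $\cW$ is neither a triangle nor a quadrilateral.
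\end{thm}

\begin{cor}\label{corB}
Let $g\in C^2([0,\infty))$ satisfy $g'(0)=0$, $g''>0$ on $(0,\infty)$ and $g(t)\le C(1+t)$. Then every solution $u\in C^2(\R^2)$ of the Euler--Lagrange equation of $\int g(|Du|)\,dx$ is affine.
\end{cor}

\begin{rmk}
\emph{(i).} By Corollary \ref{corB}, the breakdown suggested in \cite{FB} does not occur. The second case in the alternative of \cite{Fu} can only occur for triangles and quadrilaterals; see also Remark \ref{onto}.

\emph{(ii).} For rectangles, the failure of (i) is well known: $u=x_1x_2$ is a solution whenever $F=\phi_1(\xi_1)+\phi_2(\xi_2)$. We construct one counterexample for each triangle and each quadrilateral. We do not claim that every $F$ with such a Wulff shape has a non-affine solution.

\emph{(iii).} The analogous statement in $\R^4$ is false even for smooth uniformly convex Wulff shapes, by the work of Mooney and Yang \cite{MY}.
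\end{rmk}
\bigskip

\noindent
\textbf{1.3. Applications to mean curvature equations.} For minimal graphs, the hypotheses of Theorem \ref{thA} are always satisfied.

\begin{thm}\label{thC}
Let $g$ be a smooth Riemannian metric on $\R^3$ whose coefficients are periodic in $x=(x_1,x_2)$ and independent of $x_3$. For each $p\in\R^2$ there is a unique $v_p\in\cP$ such that the graph $x_3=p\cdot x+v_p(x)$ is minimal. Every entire minimal graph $x_3=u(x)$ is a vertical translate of one of these.
\end{thm}

\begin{rmk}
There is no curvature or smallness assumption on $g$. The theorem covers $M\times\R$, where $M$ is the universal cover of any Riemannian two-torus. It also covers every left-invariant metric on the universal cover of the group of Euclidean motions of the plane, for graphs in the direction of a translation.
\end{rmk}

Next we allow a periodic right hand side.

\begin{thm}\label{thD}
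Let $f\in C^\infty(\R^2)$ be periodic. The equation
\begin{equation}\label{pmc}
\dv\frac{Du}{\sqrt{1+|Du|^2}}=f\quad\mbox{in }\R^2
\end{equation}
has a solution of the form $p\cdot x+c+v(x)$ with $v\in\cP$ if and only if $f=\dv\omega$ for some smooth periodic vector field $\omega$ with $|\omega|<1$. In that case every $p\in\R^2$ occurs, $v$ is determined by $p$, and every solution $u\in C^2(\R^2)$ has this form.
\end{thm}

If there is no such $\omega$, we make no assertion about solutions of other forms. By duality, Theorem \ref{thC} also gives a periodic version of Calabi's theorem on maximal surfaces \cite{Ca}.

\begin{cor}\label{corD}
Let $f\in C^\infty(\R^2)\cap\cP$. If $\varphi\in C^2(\R^2)$ satisfies $|D\varphi|<1$ and
$$\dv\frac{D\varphi}{\sqrt{1-|D\varphi|^2}}=f\quad\mbox{in }\R^2,$$
then $\varphi$ is an affine function plus a periodic function.
\end{cor}
\bigskip

Section 2 contains the proof of Theorem \ref{thA}. We measure the slope of $u$ against the solutions of the cell problem and show that, for a nontrivial solution, this slope tends to infinity. A lattice difference argument then produces a saddle point. Blowing down the four level curves that issue from it, we find that $\cW$ has at most four extreme points. Section 3 proves Theorem \ref{thB}. In Section 4 we solve the cell problem for mean curvature equations by the method of continuity and deduce the remaining results.
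\bigskip

The following notation is used throughout.

$\bullet$ $B_r(x)$ is the open disc with centre $x$ and radius $r$, and $B_r=B_r(0)$.

$\bullet$ $\xi^\perp=(-\xi_2,\xi_1)$, so that $\xi^\perp\cdot\eta^\perp=\xi\cdot\eta$ and $\xi^\perp\cdot\eta=-\xi\cdot\eta^\perp$.

$\bullet$ $u_p(x)=p\cdot x+v_p(x)$ and $\sigma_p(x)=a(x,Du_p(x))$.

$\bullet$ $S(y)=\max_{\xi\in\cW}\xi^\perp\cdot y$. This function is subadditive and positively homogeneous.

\section{Equations with periodic coefficients}

In this section (H1) or (H2) is in force. Under (H1) we put $M_0=0$. Under (H2) we fix $M_0\ge0$ such that $D^2F(\xi)>0$ for $|\xi|\ge M_0$. In both cases $|p|\ge M_0$ implies $|Du_p|\ge M_0$.

We often use the following form of the maximum principle:
\begin{equation}\label{mp}
\begin{gathered}
\mbox{if $w$ is the difference of two entire solutions and $t\in\R$,}\\
\mbox{then all components of $\{w>t\}$ and of $\{w<t\}$ are unbounded.}
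\end{gathered}
\end{equation}
Indeed, if a component $U$ were bounded, testing the two equations with $(w-t)1_U$ and using strict monotonicity would give $Dw=0$ in $U$. This is impossible because $w=t$ on $\partial U$.

\subsection{The cell problem}

\begin{lem}\label{ineq}
Let $K,\delta>0$. There are $c,C>0$ such that, for all $x,\xi\in\R^2$ and $|\eta|\le K$,

(i) $\cE(x,\xi,\eta)\ge c|\xi-\eta|$ if $|\xi-\eta|\ge\delta$;

(ii) $|a(x,\xi)-a(x,\eta)|^2\le C\cE(x,\xi,\eta)$;

(iii) $\cE(x,\xi,\eta)\ge c\min\{|\xi-\eta|,|\xi-\eta|^2\}$ if $|\eta|\ge M_0$.
\end{lem}

\begin{proof}
For $|e|=1$, the function $t\mapsto(a(x,\eta+te)-a(x,\eta))\cdot e$ is increasing. By compactness, its value at $t=\delta$ has a positive lower bound. This gives (i).

For $|\xi-\eta|\ge1$, (ii) follows from (i), since $a$ is bounded. For $|\xi-\eta|\le1$ we have $a(x,\xi)-a(x,\eta)=A(\xi-\eta)$, where $A$ is an average of $D_\xi a$. The matrix $A$ is bounded. It is uniformly positive under (H1), and symmetric and nonnegative under (H2). In either case $|A\zeta|^2\le CA\zeta\cdot\zeta$, which gives (ii).

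Finally, $D_\xi a$ is uniformly positive near $\{M_0\le|\eta|\le K\}$. This gives (iii) for small $|\xi-\eta|$, and (i) gives it for the remaining $\xi$.
\end{proof}

\begin{lem}\label{field}
The solution $v_p\in\cP$ of \eqref{cell} is unique and smooth in $(x,p)$. The map
$$\Gamma(x,p)=(x,Du_p(x))$$
is a diffeomorphism of $\R^4$ onto an open subset of $\R^4$.
\end{lem}

\begin{proof}
Uniqueness follows by testing with the difference of two solutions. The rest is trivial under (H2), so assume (H1). The linearization of \eqref{cell} is an isomorphism between H\"older spaces of periodic functions with mean zero, by the Lax--Milgram theorem and the Schauder estimates. Smoothness therefore follows from the implicit function theorem.

Let $w=u_p-u_q$ with $p\ne q$, or $w=e\cdot D_pu_p$ with $e\neq0$. It suffices to show that $Dw$ never vanishes; this type of fact is known from \cite{AN}. The function $w$ is nonconstant, $Dw$ is periodic, and $\dv(A\,Dw)=0$ with $A$ smooth and elliptic. By the Hartman--Wintner theorem \cite{HW}, $w-w(x_0)$ vanishes to a finite order $m\ge2$ at any critical point $x_0$, and its leading Taylor polynomial is harmonic after a linear change of variables. So each zero of $Dw$ is isolated and has index $1-m<0$. The indices of a vector field on the torus add up to zero. Hence there are no zeros.
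\end{proof}

\begin{rmk}
In general $\Gamma$ is not onto. If $a=b(x_1)\xi/\sqrt{1+|\xi|^2}$ with $b>0$, the first component of $\sigma_p$ is a constant of modulus less than $\min b$. Where $b>\min b$, the vectors $(t,0)$ with $t$ large are thus not of the form $Du_p(x)$. This is the reason for Lemmas \ref{chord}--\ref{calib} below.
\end{rmk}

\begin{lem}\label{hom}
(i) $\bar a$ is continuous, bounded and strictly monotone, and $S(y)+S(-y)>0$ for $y\ne0$.

(ii) $\|v_p\|_{L^1(Q)}\le C(1+|p|)$.

(iii) Uniformly for $|e|=1$ and for $\alpha$ in a bounded set,
$$\lim_{\beta\to\pm\infty}\bar a(\alpha e-\beta e^\perp)^\perp\cdot e=\pm S(\pm e).$$
\end{lem}

\begin{proof}
Since $\sigma_p-\sigma_q$ is periodic and divergence free,
$$\int_Q\cE(x,Du_p,Du_q)\,dx=(\bar a(p)-\bar a(q))\cdot(p-q).$$
Thus $\bar a$ is strictly monotone, and $\cW$ has positive width in every direction. This proves (i). By Lemma \ref{ineq}(i), $|Du_p-Du_0|\le1+C\cE(x,Du_p,Du_0)$. Integrating and using the Poincar\'e inequality, we get (ii).

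Let $q=\alpha e-\beta e^\perp$ with $\beta>0$. For any $q'$, monotonicity and boundedness of $\bar a$ give
$$(\bar a(q)-\bar a(q'))^\perp\cdot e\ge-C(|\alpha|+|q'|)/\beta .$$
Let $q'$ run through a finite set whose image is $\varepsilon$-dense in $\bar a(\R^2)$. This yields (iii) for $\beta\to+\infty$. For the other limit, replace $e$ by $-e$.
\end{proof}

\subsection{The slope of a solution}

From now on $u$ is an entire solution of \eqref{main} and $\sigma=a(x,Du)$. A bounded gradient is handled by lattice differences, as in \cite{MS,LL}.

\begin{lem}\label{bounded}
If $Du$ is bounded, then $u=u_p+c$ for some $p$ and $c$.
\end{lem}

\begin{proof}
For $k\in\Z^2$, the function $w=u(\cdot+k)-u$ is bounded and $J=\sigma(\cdot+k)-\sigma$ is divergence free. By Lemma \ref{ineq}(ii), $|J|^2\le CJ\cdot Dw$. Testing with $\zeta^2w$, where $\zeta\in C_c^\infty(\R^2)$, gives $\int\zeta^2J\cdot Dw\le C\int|D\zeta|^2$. A logarithmic cut-off shows that $J\cdot Dw\equiv0$, so $Dw\equiv0$. Hence $Du$ is periodic, and Lemma \ref{field} applies.
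\end{proof}

The next lemma uses Carleman's method. For minimal graphs, results of this kind are in \cite{Mi,LW,Tk}.

\begin{lem}\label{disjoint}
For each $M$ there is $m_M$ with the following property. Let $M_0\le|p|\le M$ and $w=u-u_p$. If $U_1,\dots,U_m$ are pairwise disjoint and each $U_i$ is a component of a set $\{w>t_i\}$, then $m\le m_M$.
\end{lem}

\begin{proof}
Put $J=\sigma-\sigma_p$ and $\cE=J\cdot Dw$. By Lemma \ref{ineq},
\begin{equation}\label{point}
|Dw|\le C(\cE+\sqrt{\cE}),\qquad |Dw|\le1+C\cE,\qquad |J|\le C\min\{1,\sqrt\cE\}.
\end{equation}
Here and below $C,C_1,C_2$ depend only on $a$ and $M$. We may assume $m\ge2$. By \eqref{mp}, there is $r_0$ such that $\partial B_r$ meets every $U_i$ for $r\ge r_0$. The locally Lipschitz function $w_i=(w-t_i)1_{U_i}$ therefore vanishes somewhere on each of these circles. Let $\ell_i(r)$ be the length of $U_i\cap\partial B_r$, and let
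$$E_i(r)=\int_{U_i\cap B_r}\cE\,dx=\int_{\partial B_r}w_i\,J\cdot\frac{x}{r}\,ds .$$
Then $E_i(r)>0$ for $r>r_0$, and $\sum_i\ell_i(r)\le2\pi r$.

\emph{Step 1: a differential inequality.} For a.e. $r>r_0$, \eqref{point} and the Cauchy--Schwarz inequality give
$$\max_{\partial B_r}w_i\le C\Big(E_i'+\sqrt{\ell_iE_i'}\Big),\qquad \int_{U_i\cap\partial B_r}|J|\,ds\le C\min\Big\{\ell_i,\sqrt{\ell_iE_i'}\Big\}.$$
Multiplying these bounds, we obtain
\begin{equation}\label{carleman}
E_i\le C_1\ell_iE_i' .
\end{equation}

\emph{Step 2: thin domains have little energy.} Let $r>2r_0$, $T=\max_{\overline B_{r/2}}w_i$ and $\tilde w=\min\{w_i,T\}$. By \eqref{mp}, $\tilde w$ takes both values $0$ and $T$ on every circle $\partial B_s$ with $r/2<s<r$. Hence
$$\frac{Tr}2\le\int_{B_r}|D\tilde w|\,dx\le\pi r^2+C\int_{B_r}J\cdot D\tilde w\,dx\le\pi r^2+C_2T\ell_i(r),$$
where the last step uses the divergence theorem. If $\ell_i(r)\le r/(4C_2)$, it follows that $T\le4\pi r$, and so
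\begin{equation}\label{thin}
E_i(r/2)\le Cr^2 .
\end{equation}

\emph{Step 3: counting.} For each $r$, at most $8\pi C_2$ indices have $\ell_i(r)>r/(4C_2)$. So there is a set $I$ of $k\ge m-8\pi C_2$ indices for which \eqref{thin} holds along a common sequence $r\to\infty$. By \eqref{carleman},
$$\sum_{i\in I}\frac{E_i'}{E_i}\ge\frac1{C_1}\sum_{i\in I}\frac1{\ell_i}\ge\frac{k^2}{2\pi C_1r}.$$
Integrating and comparing with \eqref{thin} gives $k^2/(2\pi C_1)\le2k$. Thus $m\le4\pi C_1+8\pi C_2$.
\end{proof}

We define the \emph{slope} $P:\R^2\to\R^2\cup\{\infty\}$ of $u$ by
$$P(x)=p\quad\mbox{if }Du(x)=Du_p(x),$$
and $P(x)=\infty$ if there is no such $p$. By Lemma \ref{field}, $P$ is well defined, the set $\{P\ne\infty\}$ is open, and $P$ is $C^1$ on it. If $x_j\to x$ and $P(x_j)\to p\in\R^2$, then $P(x)=p$. Hence $P$ is continuous as a map into the sphere. The set $P^{-1}(p)$ consists of the critical points of $u-u_p$.

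\begin{lem}\label{qr}
On $\{M_0\le|P|<\infty\}$ the Jacobian $\det DP$ does not take both signs, and
$$|DP|^2\le C_M|\det DP|\quad\mbox{on }\{M_0\le|P|\le M\}.$$
If $P(x)=p$, $|p|\ge M_0$ and $DP(x)\ne0$, then $\det D^2(u-u_p)(x)<0$.
\end{lem}

\begin{proof}
Let $P(x)=p$ and $X=D^2(u-u_p)(x)$. Since $u$ and $u_p$ have the same gradient at $x$, subtracting their equations gives $\operatorname{tr}(D_\xi a(x,Du_p(x))X)=0$. By ellipticity, $|X|^2\le-C_M\det X$. Differentiating the definition of $P$ gives $X=G(x,p)DP(x)$, where $G=D_pDu_p$. The matrix $G$ is invertible, continuous and periodic in $x$, so $\det G$ has a constant sign. All the assertions follow.
\end{proof}

We call $p\in\R^2$ \emph{regular} if $|p|>M_0$ and $\det DP\ne0$ on $P^{-1}(p)$. By Sard's theorem, almost every $p$ with $|p|>M_0$ is regular. For regular $p$, all critical points of $u-u_p$ are nondegenerate saddles.

\begin{lem}\label{valence}
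If $p$ is regular and $|p|\le M$, then $P^{-1}(p)$ has at most $m_M$ points.
\end{lem}

\begin{proof}
Let $x^1,\dots,x^k$ be distinct critical points of $w=u-u_p$, and let $t_i=w(x^i)$. Take a short segment centred at $x^i$, in the positive eigendirection of $D^2w(x^i)$, on which $w>t_i$ except at $x^i$. Let $U_i$ and $U_i'$ be the components of $\{w>t_i\}$ that contain its two halves.

We claim that no path in $\{w\ge t_i\}\setminus\{x^i\}$ joins $U_i$ to $U_i'$. Such a path could be completed to a closed curve $\gamma\subset\{w\ge t_i\}$ which, near $x^i$, is the segment traversed once. Take two points close to $x^i$ in the negative eigendirection, one on each side of the segment. The winding numbers of $\gamma$ about them differ by one. But both points lie in unbounded components of $\{w<t_i\}$, so both winding numbers vanish. This proves the claim.

Any two of the sets $U_i,U_i'$ $(1\le i\le k)$ are nested or disjoint, so the minimal ones are pairwise disjoint. Form a multigraph with the minimal sets as vertices and with $k$ edges. The $i$-th edge joins one minimal set contained in $U_i$ to one contained in $U_i'$. Suppose there is a cycle, possibly a loop, and let $i$ be an edge of it with the least $t_i$. For each other edge $j$ of the cycle, $U_j\cup\{x^j\}\cup U_j'$ is a path connected subset of $\{w\ge t_i\}\setminus\{x^i\}$. These sets link $U_i$ to $U_i'$, contrary to the claim. So the graph is a forest and has more than $k$ vertices. Now apply Lemma \ref{disjoint}.
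\end{proof}

The following alternative is close in spirit to the gradient continuity theorem of De Silva and Savin \cite{DS} for planar problems with a gradient constraint.

\begin{lem}\label{proper}
If $Du$ is unbounded, then $P(x)\to\infty$ as $|x|\to\infty$.
\end{lem}

\begin{proof}
Fix $M>M_0$ and let $\theta=\min\{\max\{|P|,M\},M+3\}$. This function is locally Lipschitz. By Lemmas \ref{qr} and \ref{valence} and the area formula,
$$\int_{\R^2}|D\theta|^2\,dx\le C\int_{\{M<|p|<M+3\}}\#P^{-1}(p)\,dp<\infty .$$
Since $(\osc_{\partial B_r}\theta)^2\le2\pi r\int_{\partial B_r}|D\theta|^2\,ds$ for a.e. $r$, there are radii $r_j\uparrow\infty$ with $\osc_{\partial B_{r_j}}\theta<1$. After passing to a subsequence, one of the following holds.

(a) $|P|>M+1$ on every $\partial B_{r_j}$. We then set $A=\{M<|p|<M+1\}$.

(b) $|P|<M+2$ on every $\partial B_{r_j}$. We then set $A=\{M+2<|p|<M+3\}$.

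In both cases $P:B_{r_j}\cap P^{-1}(A)\to A$ is a proper map into a connected set, and its Jacobian does not take both signs. By degree theory, all regular $p\in A$ have the same number $d_j$ of preimages in $B_{r_j}$. The sequence $d_j$ is nondecreasing and bounded, hence constant for $j\ge j_0$.

Thus $P$ takes no regular value from $A$ in $\Omega=\R^2\setminus\overline B_{r_{j_0}}$. By the inverse function theorem, $\det DP=0$ on $\Omega\cap P^{-1}(A)$, and then $DP=0$ there by Lemma \ref{qr}. For $p\in A$, the set $\Omega\cap P^{-1}(p)$ is therefore open and closed in $\Omega$. It misses the circles $\partial B_{r_j}$, so it is empty.

As $\Omega$ is connected, we get $|P|\ge M+1$ in $\Omega$ in case (a), and $|P|\le M+2$ in $\Omega$ in case (b). In case (b), $Du$ would be bounded. So (a) holds for every $M$.
\end{proof}

\subsection{Bernstein type result}

Define the conjugate functions $h,h_p\in C^2(\R^2)$ by
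$$Dh=\sigma^\perp,\qquad Dh_p=\sigma_p^\perp,\qquad h(0)=h_p(0)=0 .$$
They have a common Lipschitz constant. The function $h_p(x)-\bar a(p)^\perp\cdot x$ is periodic, and hence bounded uniformly in $p$. As in the work of Jenkins and Serrin \cite{JS}, we shall find curves along which $h$ increases at the largest possible rate. The first lemma identifies that rate.

\begin{lem}\label{blow}
Every sequence $R_j\to\infty$ has a subsequence along which $h(R_jx)/R_j$ converges locally uniformly to a Lipschitz function $H$, and
$$H(y)-H(y')\le S(y-y')\quad\mbox{for all }y,y'\in\R^2 .$$
\end{lem}

\begin{proof}
Convergence follows from the Arzel\`a--Ascoli theorem. Fix $|e|=1$, $0\le\zeta\in C_c^\infty(\R^2)$ and $R\ge1$, and put $\zeta_R=\zeta(\cdot/R)$. For $t\ge1$ let $p=-te^\perp$ and $J=\sigma_p-\sigma$. Monotonicity and $\dv J=0$ give
$$0\le\int\zeta_RJ\cdot(Du_p-Du)=t\int\zeta_RJ^\perp\cdot e-\int v_p\,J\cdot D\zeta_R-\int\zeta_RJ\cdot Du .$$
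By Lemma \ref{hom}(ii), the second integral on the right has modulus at most $CRt$, where $C=C(a,\zeta)$. The third is bounded independently of $t$. By periodicity, $\int\zeta_R\sigma_p=R^2\bar a(p)\int\zeta+O(R)$, uniformly in $p$. Divide by $t$ and let $t\to\infty$ to obtain
$$\int\zeta_R\,Dh\cdot e\le R^2S(e)\int\zeta+CR .$$
Now divide by $R^2$ and let $R=R_j\to\infty$. This gives $DH\cdot e\le S(e)$ almost everywhere, which implies the lemma.
\end{proof}

Let $M\ge0$. The set $\Gamma(\R^2\times\overline B_M)$ is compact modulo $\Z^2$ and lies in the open periodic set $\Gamma(\R^2\times B_{M+1})$. So $|Du-Du_q|$ has a positive lower bound when $|q|\le M$ and $|P|\ge M+1$. Write $w=u-u_q$ and $z=h-h_q$. By Lemma \ref{ineq}(i), there is $c_M>0$ such that
\begin{equation}\label{rate}
Dz\cdot(Dw)^\perp=(\sigma-\sigma_q)\cdot Dw\ge c_M|Dw|>0\quad\mbox{if }|q|\le M,\ |P|\ge M+1 .
\end{equation}
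This leads to a mean value theorem for the slope.

\begin{lem}\label{chord}
For each $M$ there is $K_M$ with the following property. Suppose $x\ne y$, $|q|\le M$ and
$$u(y)-u(x)=u_q(y)-u_q(x),\qquad h(y)-h(x)=h_q(y)-h_q(x).$$
Then $|P|<M+1$ at some point of $B_{K_M|y-x|}(x)$.
\end{lem}

\begin{proof}
Let $w,z$ be as above, so that $w(x)=w(y)$ and $z(x)=z(y)$. Put $C_0=2\sup|a|$ and $K_M=2+C_0/c_M$. Suppose that $|P|\ge M+1$ in $B=B_{K_M|y-x|}(x)$. By \eqref{rate}, the $C^1$ vector field
$$V=\frac{(Dw)^\perp}{Dz\cdot(Dw)^\perp}$$
satisfies $|V|\le1/c_M$ and $V\cdot Dz=1$ in $B$. Move each point $x'$ of the segment $[x,y]$ along the flow of $V$ for the time $z(x)-z(x')$. This time has modulus at most $C_0|y-x|$, so the trajectory stays in $B$. The endpoints $x$ and $y$ do not move. We obtain a path from $x$ to $y$ in $B\cap\{z=z(x)\}$.

By \eqref{rate}, this set is a one-dimensional manifold on which the tangential derivative of $w$ never vanishes. So $w$ is injective on each of its components. This contradicts $w(x)=w(y)$.
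\end{proof}

\begin{lem}\label{saddle}
If $Du$ is unbounded, then $P^{-1}(p)\neq\emptyset$ for some regular $p$.
\end{lem}

\begin{proof}
\emph{Step 1: $P$ is finite somewhere.} Suppose $P\equiv\infty$. For $k\in\Z^2\setminus\{0\}$ and $x\in\R^2$ we have
$$u_q(x+k)-u_q(x)=q\cdot k,\qquad h_q(x+k)-h_q(x)=\bar a(q)^\perp\cdot k .$$
Let $q$ run through the line $q\cdot k=u(x+k)-u(x)$. By Lemma \ref{hom}, $\bar a(q)^\perp\cdot k$ takes every value in the nonempty interval $(-S(-k),S(k))$. By Lemma \ref{chord}, $h(x+k)-h(x)$ cannot lie in this interval. Since $\R^2$ is connected,
$$\mbox{either }\ h(\cdot+k)-h\ge S(k)\ \mbox{ in }\R^2\quad\mbox{or}\quad h(\cdot-k)-h\ge S(-k)\ \mbox{ in }\R^2 .$$
Let $\eta$ be the gradient of a blow-down $H$ at a point of differentiability. Iterating these inequalities and using Lemma \ref{blow}, we find that $\eta\cdot k=S(k)$ or $\eta\cdot(-k)=S(-k)$. Lattice directions are dense, so the closed set $Z=\{e\in\partial B_1:\eta\cdot e=S(e)\}$ and its reflection $-Z$ cover $\partial B_1$. They are disjoint by Lemma \ref{hom}(i). This contradicts the connectedness of $\partial B_1$.

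\emph{Step 2: a regular value is attained.} By Step 1 and Lemma \ref{proper}, $P$ is nonconstant and the open set $\{M_0<|P|<\infty\}$ is nonempty. If $DP$ vanished on this set, some nonempty level set of $P$ would be open and closed, which is impossible. So $\det DP\ne0$ at one of its points, by Lemma \ref{qr}. Its image then has interior points and contains a regular value.
\end{proof}

We orient the level curves of a function $w$ by $(Dw)^\perp$.

\begin{lem}\label{calib}
Let $Du$ be unbounded, $p\in\R^2$ and $\varepsilon>0$. There are $L,R_0>0$ with the following property. If an oriented level arc of $u-u_p$ runs from $x$ to $y$ outside $B_{R_0}$, and $|y-x|=L$, then
$$h(y)-h(x)\ge S(y-x)-\varepsilon L .$$
\end{lem}

\begin{proof}
Put $e=(y-x)/L$ and $c_0=c_{|p|}$. We may assume $\varepsilon<c_0$. By Lemma \ref{proper} and \eqref{rate}, if $R_0$ is large, then $h-h_p$ increases along the arc at a rate of at least $c_0$. Hence
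\begin{equation}\label{lower}
h(y)-h(x)\ge-LS(-e)+c_0L-C .
\end{equation}
By Lemma \ref{hom}(iii), choose $\beta_0>0$, independent of $e$, such that
$$|\bar a(\alpha e\mp\beta_0e^\perp)^\perp\cdot e\mp S(\pm e)|\le\varepsilon/2\quad\mbox{for }|\alpha|\le|p|+1 .$$
Let $M=|p|+1+\beta_0$. On the rectangle $|\alpha|\le|p|+1$, $|\beta|\le\beta_0$, set $q=\alpha e-\beta e^\perp$ and consider the continuous functions
$$\Psi_1=(u_q-u)(y)-(u_q-u)(x),\qquad \Psi_2=(h_q-h)(y)-(h_q-h)(x).$$
Since $u-u_p$ has the same value at $x$ and $y$,
$$\Psi_1=L(\alpha-p\cdot e)+O(1),\qquad \Psi_2=L\,\bar a(q)^\perp\cdot e-(h(y)-h(x))+O(1).$$
The errors are bounded in terms of $a$ and $M$ only.

Fix $L$ so large that these errors and the constant in \eqref{lower} are less than $L\min\{1,\varepsilon\}/4$. Suppose the conclusion fails. Then $\pm\Psi_1>0$ on the sides $\alpha=\pm(|p|+1)$, and $\Psi_2>0$ on the side $\beta=\beta_0$. By \eqref{lower}, $\Psi_2<0$ on the side $\beta=-\beta_0$. By the Poincar\'e--Miranda theorem, $\Psi_1$ and $\Psi_2$ have a common zero. Lemma \ref{chord} gives a point of $B_{K_ML}(x)$ at which $|P|<M+1$. For $R_0$ large, this contradicts Lemma \ref{proper}.
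\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
By Lemma \ref{bounded}, it suffices to show that if $Du$ is unbounded, then $\cW$ is the convex hull of four points. Take $p$ from Lemma \ref{saddle}, $x^0\in P^{-1}(p)$ and $w=u-u_p$. The function $w$ has finitely many critical points, all nondegenerate saddles.

\emph{Step 1: four branches.} The closed set $\Sigma=\{w=w(x^0)\}$ is a one-dimensional manifold away from the saddles. At each saddle on $\Sigma$, four arcs meet, and they are alternately outgoing and incoming. There is no Jordan curve in $\Sigma$, because by \eqref{mp} the function $w$ would be constant inside it.

Continue the two outgoing arcs at $x^0$ forwards, leaving any saddle on the way by an outgoing arc. Continue the two incoming arcs backwards in the same manner. As $\Sigma$ is a locally finite graph without endpoints or cycles, we obtain four simple curves that tend to infinity and meet only at $x^0$.

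\emph{Step 2: the growth of $h$ on a branch.} Let $\gamma(s)$, $s\ge0$, be a branch, parametrized by arc length from $x^0$. We claim that
\begin{equation}\label{branch}
\liminf_{s\to\infty}\frac{\pm h(\gamma(s))-S(\pm\gamma(s))}{|\gamma(s)|}\ge0,
\end{equation}
with the upper sign if $\gamma$ is outgoing and the lower sign if it is incoming.

By Lemma \ref{proper} and \eqref{rate}, the Lipschitz function $\pm(h-h_p)$ eventually increases along $\gamma$ at a fixed positive rate. Hence $s\le C(1+|\gamma(s)|)$. Given $\varepsilon>0$, take $L,R_0$ from Lemma \ref{calib}, and choose $s_0$ such that $\gamma$ stays outside $B_{R_0}$ for $s\ge s_0$. Cut $\gamma|_{[s_0,s]}$ into at most $s/L$ consecutive arcs with chords of length $L$, and one last arc with a shorter chord. Add the inequalities of Lemma \ref{calib} and use the subadditivity of $S$. This gives
$$\pm h(\gamma(s))\ge S(\pm\gamma(s))-\varepsilon s-C_\varepsilon ,$$
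and \eqref{branch} follows.

\emph{Step 3: the blow-down.} For $R>|x^0|$, stop each branch when it first reaches $\partial B_R$. The two outgoing branches form a cross-cut of $B_R$, and the two incoming branches lie on opposite sides of it. So the endpoints of outgoing and incoming branches alternate on $\partial B_R$. Divide them by $R$ and let $R\to\infty$ along a sequence for which Lemma \ref{blow} applies. After passing to a subsequence, we obtain points $y_j=(\cos\theta_j,\sin\theta_j)$ with
$$\theta_1\le\theta_2\le\theta_3\le\theta_4\le\theta_5=\theta_1+2\pi ,$$
where even $j$ correspond to outgoing branches. Put $d_j=(-1)^jy_j$. By \eqref{branch}, $(-1)^jH(y_j)\ge S(d_j)$. Lemma \ref{blow} then gives, for $1\le j\le4$,
\begin{equation}\label{additive}
S(d_j)+S(d_{j+1})\le(-1)^j\big(H(y_j)-H(y_{j+1})\big)\le S(d_j+d_{j+1}).
\end{equation}

\emph{Step 4: the shape of $\cW$.} Choose $\xi^j\in\cW$ with $(\xi^j)^\perp\cdot(d_j+d_{j+1})=S(d_j+d_{j+1})$. By \eqref{additive}, the equality $S(y)=(\xi^j)^\perp\cdot y$ holds at $y=d_j$ and at $y=d_{j+1}$. It therefore holds on the convex cone $\mathcal C_j$ generated by these two vectors.

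By \eqref{additive} and Lemma \ref{hom}(i), $d_j+d_{j+1}\ne0$. Hence $0<\theta_{j+1}-\theta_j<2\pi$. The vector $d_j$ has polar angle $\psi_j=\theta_j-j\pi$, and
$$|\psi_{j+1}-\psi_j|<\pi,\qquad \psi_5-\psi_1=-2\pi .$$
By the first relation, $\mathcal C_j$ contains all directions with polar angle between $\psi_j$ and $\psi_{j+1}$. By the second, the four cones cover $\R^2$. Thus $S(y)=\max_j(\xi^j)^\perp\cdot y$ for all $y$, that is, $\cW=\operatorname{conv}\{\xi^1,\xi^2,\xi^3,\xi^4\}$.
\end{proof}

\section{Variational integrals of linear growth}

We obtain the counterexamples for Theorem \ref{thB} from the solution $x_1x_2$ by a projective change of the flux.

\begin{lem}\label{example}
Let $I_1,I_2$ be open intervals, and let $b\in\R^2$ and $c>0$ satisfy $1+b\cdot\sigma\ge c(1+|\sigma|)$ on $I_1\times I_2$. Put $T(\sigma)=\sigma/(1+b\cdot\sigma)$. There is a smooth admissible $F$, with $D^2F>0$ everywhere and $DF(\R^2)=T(I_1\times I_2)$, for which $\dv DF(Du)=0$ has a smooth non-affine entire solution.
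\end{lem}

\begin{proof}
Choose smooth functions $\phi_i$ on $\R$ with $\phi_i''>0$ and $\phi_i'(\R)=I_i$. Put $F_0(q)=\phi_1(q_1)+\phi_2(q_2)$ and $\sigma=DF_0(q)$. The map $\xi(q)=q+F_0(q)b$ preserves each line parallel to $b$ and has derivative $1+b\cdot\sigma\ge c$ along it. So it is a diffeomorphism of $\R^2$. Define $F(\xi(q))=F_0(q)$. Differentiating twice, we find
$$DF(\xi)=T(\sigma),\qquad (D_q\xi)^{T}D^2F(\xi)\,D_q\xi=\frac{D^2F_0(q)}{1+b\cdot\sigma}>0 .$$
Since $T$ is bounded on $I_1\times I_2$, $F$ is admissible.

Now let $q=(x_2,x_1)$ and $h=\phi_1(x_2)-\phi_2(x_1)$, so that $D_xh=\sigma^\perp$. The map $y(x)=x+h(x)b^\perp$ is a diffeomorphism of $\R^2$, for the same reason as $\xi(q)$. A direct computation gives
$$\xi\cdot dy=d\big(x_1x_2+(b_1x_1-b_2x_2)h\big)+2b_1\phi_2(x_1)\,dx_1+2b_2\phi_1(x_2)\,dx_2 .$$
This form is closed, so $\xi=Du(y)$ for a smooth non-affine function $u$ on $\R^2$. Moreover,
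$$DF(Du)^\perp\cdot dy=\frac{\sigma^\perp\cdot(dx+b^\perp dh)}{1+b\cdot\sigma}=dh$$
is closed. This means that $\dv_y DF(Du)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
\emph{Sufficiency of (ii).} If $F$ is admissible, then $a=DF$ satisfies (H2) and $v_p=0$. So Theorem \ref{thA} applies.

\emph{Necessity of (ii).} Let $B$ be an invertible matrix and $\eta\in\R^2$. If $u$ is a solution for $F$, then $u(B^{-1}x)$ is a solution for $F(B^T\xi)+\eta\cdot\xi$, whose Wulff shape is $B\cW_F+\eta$. So we may normalize $\cW$ by an affine map.

For a triangle, apply Lemma \ref{example} with $I_1=I_2=(0,\infty)$ and $b=(1,1)$.

For a quadrilateral, we may take the vertices to be $(0,0)$, $(1,0)$, $(\alpha,\beta)$, $(0,1)$, with $\alpha,\beta>0$ and $\alpha+\beta>1$. Put
$$(s_1,s_2)=\frac{(\alpha,\beta)}{\alpha+\beta-1},\qquad I_i=(0,s_i),\qquad b_i=1-\frac1{s_i}.$$
At the corners of $I_1\times I_2$, the function $1+b\cdot\sigma$ takes the positive values $1$, $s_1$, $(\alpha+\beta-1)^{-1}$ and $s_2$. The projective map $T$ sends these corners to the four vertices. Hence it maps the closed rectangle onto $\cW$, and Lemma \ref{example} applies.
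\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
The function $F(\xi)=g(|\xi|)$ is admissible, and $\cW_F$ is a disc.
\end{proof}

\begin{rmk}\label{onto}
For any admissible $F$, the gradient of a non-affine entire solution is a proper map onto $\R^2$. Indeed, $P=Du$ is proper by Lemmas \ref{bounded} and \ref{proper}, and its degree is nonzero by Lemmas \ref{qr} and \ref{saddle}. So for admissible $F$ the alternative of \cite{Fu} holds with no growth condition and no exceptional value.
\end{rmk}

\section{Applications to mean curvature equations}

Let $g$ be as in Theorem \ref{thC}. The area integrand for graphs is
$$F(x,\xi)=\sqrt{\det g}\ |dx_3-\xi\cdot dx|_g=\sqrt{m(x)^2+A(x)(\xi+b(x))\cdot(\xi+b(x))}.$$
Here $m>0$, $b$ and the positive definite matrix $A$ are smooth and periodic. We have $D^2_\xi F>0$ and $A^{-1}D_\xi F\cdot D_\xi F<1$. Let $\omega$ be a smooth periodic vector field with $A^{-1}\omega\cdot\omega<1$, and set
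\begin{equation}\label{geo}
a(x,\xi)=D_\xi F(x,\xi)-\omega(x),\qquad \phi(x,\xi)=\sqrt{A(x)\xi\cdot\xi}-\omega(x)\cdot\xi .
\end{equation}
By convexity, $D_\xi F\cdot\xi\ge F(x,\xi)-F(x,0)$. Together with the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{coer}
c|\xi|\le\phi(x,\xi)\le a(x,\xi)\cdot\xi+C,\qquad a(x,\eta)\cdot\xi\le\phi(x,\xi)
\end{equation}
for all $x,\xi,\eta$. The next two propositions verify the hypotheses of Theorem \ref{thA}.

\begin{pro}\label{solv}
The field $a$ in \eqref{geo} satisfies (H1).
\end{pro}

\begin{proof}
Fix $p$. We first estimate a smooth periodic solution $v$ of \eqref{cell}. Constants depend only on $p$, $g$ and $\omega$.

\emph{Step 1: the oscillation.} Let $\mu(t)=|Q\cap\{v>t\}|$ and $y(t)=\int_Q(v-t)^+dx$, so that $y'=-\mu$ a.e. Testing \eqref{cell} with $(v-t)^+$ and using \eqref{coer}, we get $\int_{Q\cap\{v>t\}}|Dv|\,dx\le C\mu(t)$. Let $t_0$ be a median of $v$. For $t\ge t_0$, the H\"older and Sobolev--Poincar\'e inequalities give $y\le C\mu^{3/2}$. Thus $y(t_0)\le C$, and $(y^{1/3})'\le-c$ as long as $y>0$. Hence $v\le t_0+C$. In the same way $v\ge t_0-C$.

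\emph{Step 2: the gradient.} We use the maximum principle in the manner of Korevaar \cite{Ko}. Let $\nabla$, $\Delta$, $N$ and $I\!I$ be the gradient, Laplacian, upward unit normal and second fundamental form of the graph of $p\cdot x+v$. Its mean curvature $\dv_gN$ is the restriction of $\kappa=-\dv\omega/\sqrt{\det g}$. The field $Y=\partial_3$ is a Killing field with $Y\kappa=0$. Therefore
$$\Theta=g(Y,N)=\frac{\sqrt{\det g}}{F(x,p+Dv)}>0$$
satisfies the Jacobi equation
$$\Delta\Theta+\big(|I\!I|^2+\operatorname{Ric}(N,N)\big)\Theta=g(Y,\nabla\kappa)=-\Theta\,N\kappa .$$
In particular $\Delta\Theta\le C\Theta$.

On the graph, $v$ is the restriction of $\psi=x_3-p\cdot x$, whose ambient gradient and Hessian are bounded. Hence $|\Delta v|\le C$ and
\begin{equation}\label{angle}
1=Y\psi=g(Y,\nabla v)+\Theta\,N\psi\le C(|\nabla v|+\Theta).
\end{equation}
At a minimum point of the periodic function $\log\Theta-Kv$, we have $\nabla\log\Theta=K\nabla v$ and
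$$0\le\Delta(\log\Theta-Kv)\le C(1+K)-K^2|\nabla v|^2 .$$
For a large fixed $K$, this and \eqref{angle} give $\Theta\ge c$ at that point. By Step 1, $\Theta$ has a positive lower bound everywhere. Thus $|Dv|\le C$.

\emph{Step 3: the method of continuity.} With the gradient bounded, the equation is uniformly elliptic. The H\"older gradient estimate and the Schauder estimates \cite[Chapters 13 and 6]{GT} then bound all derivatives of $v$. First deform the Euclidean metric linearly into $g$, with $\omega$ replaced by $0$. Then keep $g$ fixed and use the fields $t\omega$, $0\le t\le1$. At the start, $v=0$ is a solution. The estimates are uniform along the path, so the set of parameters for which \eqref{cell} is solvable is closed. It is open by the implicit function theorem, as in Lemma \ref{field}.
\end{proof}

The second proposition rests on the classical crossing argument for minimal geodesics on a torus; see \cite{Ba}.

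\begin{pro}\label{round}
For the field $a$ in \eqref{geo}, the set $\cW$ is not a polygon.
\end{pro}

\begin{proof}
We measure oriented curves by $\mathcal L(\gamma)=\int\phi(\gamma,-\dot\gamma^\perp)\,dt$. The integrand is a Riemannian norm plus a one-form of norm less than one, that is, a smooth Randers metric. For such a metric, length minimizing curves are smooth geodesics when parametrized by length, and a geodesic is determined by any of its subarcs \cite{BCS}. By \eqref{coer}, for all $q$ and every curve $\gamma$ from $x$ to $y$,
\begin{equation}\label{cal}
h_q(y)-h_q(x)\le\mathcal L(\gamma).
\end{equation}

\emph{Step 1: short closed curves.} Let $k\in\Z^2$ be primitive, $t>0$, $q=-tk^\perp$ and $w=u_q-u_0$. By Lemma \ref{field}, $w$ induces a submersion $\R^2/\Z^2\to\R/t\Z$. It is surjective on fundamental groups, so its fibres $\gamma_s$ are connected. Orient them by $(Dw)^\perp$. Since $\int_Q(Dw)^\perp dx=tk$, the coarea formula shows that their common homology class is $k$. By the coarea formula and \eqref{coer},
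$$\int_0^t\mathcal L(\gamma_s)\,ds=\int_Q\phi(x,Dw)\,dx\le\int_Q\sigma_q\cdot Du_q\,dx+C=\bar a(q)\cdot q+C\le tS(k)+C .$$
Letting $t\to\infty$, we see that a shortest closed curve in the class $k$ has length at most $S(k)$.

\emph{Step 2: there is no vertex.} Suppose $\cW$ is a polygon with a vertex $\xi$. Then $\bar a(q_j)\to\xi$ for some sequence $q_j$. A subsequence of $h_{q_j}$ converges to a function $h_*$ that satisfies \eqref{cal}, with $h_*-\xi^\perp\cdot x$ periodic. The equality $S(y)=\xi^\perp\cdot y$ holds on an open cone. Choose linearly independent primitive vectors $k,k'$ in this cone. Let $\gamma,\gamma':\R\to\R^2$ be lifts of shortest closed curves in these classes.

By Step 1, $h_*$ gives equality in \eqref{cal} over each period of $\gamma$ and $\gamma'$, and hence on all their subarcs. The two curves stay at bounded distance from two transversal lines, so they meet. Follow $\gamma$ up to a common point and then continue along $\gamma'$. On the resulting curve $h_*$ still gives equality in \eqref{cal}. So this curve, like $\gamma$, is a minimizing geodesic. It shares a subarc with $\gamma$ and must coincide with $\gamma$. This is impossible, since it leaves in the direction $k'$.
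\end{proof}

\begin{proof}[Proof of Theorems \ref{thC} and \ref{thD}]
For Theorem \ref{thC}, take $\omega=0$ and combine Propositions \ref{solv} and \ref{round} with Lemma \ref{field} and Theorem \ref{thA}.

If $f=\dv\omega$ with $|\omega|<1$, the same argument with the Euclidean metric gives the existence, uniqueness and classification in Theorem \ref{thD}. Conversely, if \eqref{pmc} has a solution with periodic gradient, that solution is smooth, and we may take $\omega=Du/\sqrt{1+|Du|^2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
As $f$ has mean zero, $f=\dv b^\perp$ for a smooth periodic field $b$. So there is $u\in C^2(\R^2)$ with
$$\frac{D\varphi}{\sqrt{1-|D\varphi|^2}}=(Du+b)^\perp,\qquad\mbox{that is,}\qquad D\varphi=\frac{(Du+b)^\perp}{\sqrt{1+|Du+b|^2}} .$$
Since $D\varphi$ is curl free, the graph of $u$ is minimal for $g=dx_1^2+dx_2^2+(dx_3+b\cdot dx)^2$. By Theorem \ref{thC}, $Du$ is periodic. Hence so is $D\varphi$.
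\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} G. Alessandrini, V. Nesi, Univalent $\sigma$-harmonic mappings, Arch. Ration. Mech. Anal. 158 (2001), 155--171.

\bibitem{AL} M. Avellaneda, F.-H. Lin, Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques, C. R. Acad. Sci. Paris S\'er. I Math. 309 (1989), 245--250.

\bibitem{Ba} V. Bangert, Mather sets for twist maps and geodesics on tori, Dynamics Reported 1 (1988), 1--56.

\bibitem{BCS} D. Bao, S.-S. Chern, Z. Shen, An Introduction to Riemann--Finsler Geometry, Springer, 2000.

\bibitem{Be} S. Bernstein, \"Uber ein geometrisches Theorem und seine Anwendung auf die partiellen Differentialgleichungen vom elliptischen Typus, Math. Z. 26 (1927), 551--558.

\bibitem{Bers} L. Bers, Non-linear elliptic equations without non-linear entire solutions, J. Rational Mech. Anal. 3 (1954), 767--787.

\bibitem{BF} M. Bildhauer, M. Fuchs, Variants of Bernstein's theorem for variational integrals with linear and nearly linear growth, Ric. Mat. (2024).

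\bibitem{CL} L. Caffarelli, Y. Y. Li, A Liouville theorem for solutions of the Monge--Amp\`ere equation with periodic data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 97--120.

\bibitem{Ca} E. Calabi, Examples of Bernstein problems for some nonlinear equations, Proc. Sympos. Pure Math. 15 (1970), 223--230.

\bibitem{DS} D. De Silva, O. Savin, Minimizers of convex functionals arising in random surfaces, Duke Math. J. 151 (2010), 487--532.

\bibitem{FSV} A. Farina, B. Sciunzi, E. Valdinoci, Bernstein and De Giorgi type problems: new results via a geometric approach, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 741--791.

\bibitem{Fi} R. Finn, On equations of minimal surface type, Ann. of Math. 60 (1954), 397--416.

\bibitem{Fu} M. Fuchs, Lehto-type growth conditions and a Picard theorem for the gradient of entire solutions to the Euler--Lagrange equations of variational integrals with linear growth in the plane including a small extension of Moser's Bernstein result, arXiv:2611.01784.

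\bibitem{FB} M. Fuchs, M. Bildhauer, Bernstein's theorem for variational integrals of linear growth and radial structure, arXiv:2608.01435.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.

\bibitem{HW} P. Hartman, A. Wintner, On the local behavior of solutions of non-parabolic partial differential equations, Amer. J. Math. 75 (1953), 449--476.

\bibitem{HT} J. Hu, X. Tu, A Liouville theorem for plurisubharmonic functions with periodic complex Monge--Amp\`ere measure, arXiv:2610.40004.

\bibitem{Je} H. Jenkins, On two-dimensional variational problems in parametric form, Arch. Rational Mech. Anal. 8 (1961), 181--206.

\bibitem{JS} H. Jenkins, J. Serrin, Variational problems of minimal surface type II, Arch. Rational Mech. Anal. 21 (1966), 321--342.

\bibitem{JLTT} T. Jin, Y. Y. Li, H. V. Tran, X. Tu, A Liouville theorem for convex functions with periodic Monge--Amp\`ere measure, preprint, 2025.

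\bibitem{Ko} N. Korevaar, An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation, Proc. Sympos. Pure Math. 45, Part 2 (1986), 81--89.

\bibitem{LL} D. Li, L. Liang, Quadratic growth solutions of fully nonlinear elliptic equations with periodic data, arXiv:2406.13927.

\bibitem{LW} P. Li, J. Wang, Finiteness of disjoint minimal graphs, Math. Res. Lett. 8 (2001), 771--777.

\bibitem{Mi} V. M. Miklyukov, On a new approach to Bernstein's theorem and related questions for equations of minimal surface type, Mat. Sb. 108 (1979), 268--289.

\bibitem{MY} C. Mooney, Y. Yang, The anisotropic Bernstein problem, Invent. Math. 235 (2024), 211--232.

\bibitem{MS} J. Moser, M. Struwe, On a Liouville-type theorem for linear and nonlinear elliptic differential equations on a torus, Bol. Soc. Brasil. Mat. 23 (1992), 1--20.

\bibitem{Si} L. Simon, Equations of mean curvature type in 2 independent variables, Pacific J. Math. 69 (1977), 245--268.

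\bibitem{Tk} V. G. Tkachev, Disjoint minimal graphs, Ann. Global Anal. Geom. 35 (2009), 139--155.

\end{thebibliography}

\end{document}
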